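\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Banach spaces with the uniform sphere of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J. Lindenstrauss asked whether a unit ball which embeds uniformly into $\ell_2$ must be uniformly homeomorphic to the ball of $\ell_2$. We prove this, for balls and for spheres, for every infinite dimensional superreflexive space. It follows that the sphere of a separable infinite dimensional uniformly convex space is uniformly homeomorphic to the sphere of $\ell_2$ if and only if its ball contains no generalized expanders. This applies to all uniformly curved spaces and to the extremes of interpolation scales.
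\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The uniform classification of spheres}

This paper is about the following problem: for which separable infinite dimensional uniformly convex spaces $X$ is the unit sphere $S_X$ uniformly homeomorphic to $S_{\ell_2}$?

The known sufficient conditions ask for additional structure. Odell and Schlumprecht \cite{OS} treated spaces of finite cotype with an unconditional basis, and Chaatit \cite{Cha} treated lattices of finite cotype; see \cite{CD} for unitarily invariant ideals. Kalton reached subspaces of superreflexive lattices by the decomposition method \cite[Corollary 9.11]{BL}. Daher \cite{Da} and Kalton showed that complex interpolation gives uniform homeomorphisms between the spheres in the interior of a uniformly convex scale.

Corr\^ea, Ferenczi, Gesing and Tradacete \cite{CFGT} studied how to carry Daher's maps to the extreme of a scale. They obtained a uniform homeomorphism of $S_X$ onto $S_{\ell_2}$ when $X$ has a $1$-FDD and the scale $(\overline X^*,X)$ satisfies an equicontinuity condition, which they call uniformity to the right.

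We give a condition which is both necessary and sufficient. It involves no lattice, decomposition or scale, and it only concerns the finite subsets of the ball $B_X$. We do not decide whether every uniformly convex space satisfies it, which is \cite[Problem 6]{Li} and the question behind \cite{CFGT}.

\subsection{Spheres which embed into Hilbert space}

An obvious necessary condition is that $S_X$, or equivalently $B_X$, embed uniformly into $\ell_2$. This condition is much easier to verify. It is known to have two notable consequences: $X$ does not coarsely contain expanders (Ozawa \cite{Oz}), and $X$ has Property (H) of Kasparov and Yu \cite{KY}, in its degree one form (Cheng, Wang and Zhang \cite{CWZ}).

Lindenstrauss \cite[Problem 7]{Li} asked whether a uniform embedding of $B_X$ into $\ell_2$ already forces $B_X$ to be uniformly homeomorphic to $B_{\ell_2}$. Some restriction on $X$ is needed. Indeed $B_{\ell_2}$ is an absolute uniform retract, while Kalton \cite{Ka} found a subspace of $L_1$ whose ball is not. We show that the answer is positive for superreflexive spaces, and that in a much larger class Kalton's obstruction is the only one.

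Our homeomorphism does not come from a Mazur-type formula. We follow the plan of Toru\'nczyk's topological characterizations of the Hilbert cube and of Hilbert space \cite{T1,T2}, see also \cite{vM}, and carry it out with uniformly continuous maps. The geometry of $X$ enters through a general position theorem, which rests on the monotonicity of the duality map.

\subsection{Plan of the paper}

Section \ref{sec:background} collects the results we quote and a uniform version of Bing's shrinking criterion.

In Section \ref{sec:tails} we introduce spaces which separate tails (Definition \ref{def:tails}) and show that superreflexive spaces do so. We deduce that uniformly continuous maps from subsets of $\ell_2$ into $S_X$ can be approximated by uniform embeddings (Theorem \ref{thm:approx}).

In Section \ref{sec:unknot} we extend certain embeddings to uniform homeomorphisms of $S_X\times K$, where $K$ is a countable product of balls. In Section \ref{sec:shrink} these are used to shrink the fibres of the projection $S_X\times K\to S_X$, with the following outcome.

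\begin{theorem}[Theorem \ref{thm:main}]\label{A}
Let $X$ be a Banach space which contains an infinite dimensional superreflexive subspace or an unconditional basic sequence. The following are equivalent:
\begin{enumerate}
\item $S_X$ is uniformly homeomorphic to $S_{\ell_2}$;
\item $B_X$ is uniformly homeomorphic to $B_{\ell_2}$;
\item $B_X$ embeds uniformly into $\ell_2$ and is an absolute uniform retract.
\end{enumerate}
\end{theorem}

Section \ref{sec:uc} returns to uniformly convex spaces, whose balls are always absolute uniform retracts. There embeddability is decided by Poincar\'e inequalities on finite sets (Definition \ref{def:exp}), which gives the characterization announced above.

\begin{theorem}[Corollary \ref{cor:main}]
Let $X$ be a separable infinite dimensional uniformly convex space. The following are equivalent:
\begin{enumerate}
\item $S_X$ is uniformly homeomorphic to $S_{\ell_2}$;
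\item $S_X$ embeds uniformly into a Hilbert space;
\item $B_X$ does not contain generalized expanders.
\end{enumerate}
\end{theorem}

Among separable infinite dimensional superreflexive spaces, property (1) therefore passes to subspaces, to quotients and to finitely representable spaces (Corollary \ref{cor:local}). It holds for all those which are uniformly curved in the sense of Pisier (Corollary \ref{cor:curved}). We also determine exactly when it passes to the extreme of an interpolation scale (Corollary \ref{cor:scale}).

\section{Background on uniform retracts and Bing's criterion}\label{sec:background}

Banach spaces are real, and complex spaces are regarded as real ones. We write $H=\ell_2$, with norm $|\cdot|$, and $H_n$ for the span of the first $n$ unit vectors.

From now on a \emph{map} is a uniformly continuous function. An \emph{embedding} is an injective map whose inverse is uniformly continuous on the range. A \emph{homeomorphism} is a surjective embedding, and $M\simeq M'$ means that there is one from $M$ onto $M'$. Limits of maps are taken for the supremum distance $d_\infty$. Two sets are \emph{apart} if they are at positive distance. Finite products carry the maximum metric.

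By Schoenberg's theorem \cite[Chapter 8]{BL}, for each $\eta>0$ there is an embedding $\iota_\eta:H\to S_H$ with
\[
\ip{\iota_\eta(h)}{\iota_\eta(h')}=\exp(-|h-h'|^2/\eta^2).
\]
So whatever embeds into $H$ embeds into $S_H$. The radial extension of an embedding $S_X\to S_H$ is an embedding $B_X\to B_H$, onto if the first one is. Equivalent norms have homeomorphic balls and homeomorphic spheres. Every superreflexive space has an equivalent norm which is both uniformly convex and uniformly smooth.

A bounded metric space $M$ is an \emph{absolute uniform retract} (AUR) if it is a uniform retract of every metric space containing it. Equivalently, every map from a subset of a metric space into $M$ extends to the whole space (place $M$ in a ball of some $\ell_\infty(\Gamma)$ and extend coordinatewise). This property is preserved by homeomorphisms and by countable products.

\begin{thm}\label{thm:known}
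\begin{enumerate}
\item \cite[Theorem 1.26]{BL} The ball of a superreflexive space is an AUR.
\item \cite{En,OS} If $B_X$ embeds into $H$, then $X$ does not contain the spaces $\ell_\infty^n$ uniformly.
\item \cite[Theorem 2.1 and its proof]{OS} If $Y$ has a $1$-unconditional basis and does not contain the spaces $\ell_\infty^n$ uniformly, there is a homeomorphism $S_H\to S_Y$ which preserves supports.
\end{enumerate}
\end{thm}

\begin{defi}
Let $q:P\to M$ be a map, $Z\subset P$ and $\eta>0$. We say that $q$ is \emph{$\eta$-injective at $Z$} if for some $\delta>0$,
\[
z\in Z,\quad w\in P,\quad d(qz,qw)<\delta\quad\Longrightarrow\quad d(z,w)<\eta .
\]
If this holds for every $\eta>0$, then $q$ is \emph{uniformly injective at $Z$}. We omit ``at $Z$'' when $Z=P$.
\end{defi}

Thus the uniformly injective maps are the embeddings. For fixed $\eta$ and $Z$, the maps which are $\eta$-injective at $Z$ form a $d_\infty$-open set. The next lemma is the usual Baire category proof of Bing's criterion, in a relative form.

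\begin{lemma}\label{lem:bing}
Let $P,M$ be bounded complete metric spaces, $p:P\to M$ a surjective map and $Z\subset P$. Let $\mathcal N_Z$ be the closure of
\[
\{pg:\ g \text{ is a homeomorphism of } P,\ g(Z)=Z\}.
\]
Assume that for every $\eta>0$, $p$ is a limit of elements of $\mathcal N_Z$ which are $\eta$-injective at $Z$. Then $p$ is a limit of elements of $\mathcal N_Z$ which are uniformly injective at $Z$. If $Z=P$, these are homeomorphisms of $P$ onto $M$.
\end{lemma}

\begin{proof}
Fix $\eta$ and a homeomorphism $g$ with $g(Z)=Z$. Choose $\eta'$ so that $d(gz,gw)<\eta'$ implies $d(z,w)<\eta$. If $q\in\mathcal N_Z$ is $\eta'$-injective at $Z$, then $qg\in\mathcal N_Z$ is $\eta$-injective at $Z$, and $d_\infty(qg,pg)=d_\infty(q,p)$. So $\eta$-injectivity at $Z$ defines a dense open subset of the complete space $\mathcal N_Z$, and Baire's theorem applies. Finally, elements of $\mathcal N_P$ have dense range, and embeddings of $P$ have closed range.
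\end{proof}

\section{Separation of tails}\label{sec:tails}

\subsection{Spaces which separate tails}

Given a basic sequence $(y_n)$ with closed span $Y$, we denote by $Q_n$ the basis projection of $Y$ onto $[y_m]_{m>n}$.

\begin{defi}\label{def:tails}
A Banach space $X$ \emph{separates tails} if there are a basic sequence in $X$ with closed span $Y$, a map $e:S_H\to B_Y$ and $\rho>0$ such that for all $n$ and all $u,u'\in S_H$,
\[
u'\perp H_n,\quad \ip{u}{u'}\le\tfrac12\quad\Longrightarrow\quad \|Q_n(e(u)-e(u'))\|\ge\rho .
\]
\end{defi}

This property is invariant under renorming and passes from a subspace to the whole space. The following construction uses Minty's method of monotone operators \cite{Min}.

\begin{prop}\label{prop:monotone}
Let $X$ be infinite dimensional, uniformly convex and uniformly smooth. There are a basic sequence in $X$ with closed span $Y$ and a map $e:S_H\to S_Y$ such that
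\[
\|Q_n(e(u)-e(u'))\|\ge\tfrac12\dist(u-u',H_n)^2\qquad(u,u'\in S_H,\ n\in\N).
\]
\end{prop}

\begin{proof}
Let $J:X\to X^*$ be the duality function, given by $\|Jx\|=\|x\|$ and $\ip{x}{Jx}=\|x\|^2$. It is continuous, and monotone: $\ip{x-y}{Jx-Jy}\ge0$. Let $(u_j)$ be a linearly independent sequence which is dense in $S_H$. After a unitary transformation we may assume that $u_1,\dots,u_m$ span $H_m$ for every $m$.

We construct $x_m,y_m\in S_X$ such that, with $V_m=[y_1,\dots,y_m]$:
\begin{itemize}
\item[(a)] $\|v\|\le(1+2^{-m})\|v+ty_m\|$ for $v\in V_{m-1}$ and $t\in\R$;
\item[(b)] $\ip{y_m}{Jx_j}=0$ for $j<m$;
\item[(c)] $x_m\in V_m$, and $\ip{x_m}{Jx_j}+\ip{x_j}{Jx_m}=2\ip{u_m}{u_j}$ for $j\le m$.
\end{itemize}
Take any $x_1=y_1\in S_X$, and suppose the first $m-1$ steps are done. Define linear operators $A:H_{m-1}\to X$ and $A':H_{m-1}\to X^*$ by $Au_j=x_j$ and $A'u_j=Jx_j$. By (c),
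\begin{equation}\label{eq:form}
\ip{Ah}{A'h}=|h|^2 .
\end{equation}
Mazur's lemma, used inside the finite codimensional subspace $\bigcap_{j<m}\ker Jx_j$, gives $y_m$ satisfying (a) and (b). For $t\in\R$ define $F_t:H_{m-1}\to H_{m-1}$ by
\[
\ip{F_t(k)}{h}=\ip{Ak}{A'h}+\ip{Ah}{J(Ak+ty_m)} .
\]
This is continuous in $(t,k)$. By \eqref{eq:form} and the monotonicity of $J$,
\[
\ip{F_t(k)-F_t(k')}{k-k'}\ge|k-k'|^2 .
\]
Hence $F_t$ is injective and coercive, and it is onto by Brouwer's theorem. Let $k(t)$ be the point which $F_t$ sends to the orthogonal projection of $2u_m$ on $H_{m-1}$. It depends continuously on $t$, since
\[
|k(t)-k(s)|\le|F_t(k(t))-F_t(k(s))|=|F_s(k(s))-F_t(k(s))| .
\]
By (b), the vector $x(t)=Ak(t)+ty_m\in V_m$ satisfies
\[
\ip{x(t)}{A'h}+\ip{Ah}{Jx(t)}=2\ip{u_m}{h}\qquad(h\in H_{m-1}).
\]
With $t=0$ and $h=k(0)$ this reads $|h|^2+\|x(0)\|^2=2\ip{u_m}{h}\le1+|h|^2$, so $\|x(0)\|\le1$. On the other hand $\|x(t)\|\ge|t|\dist(y_m,V_{m-1})\to\infty$. Therefore $\|x(t)\|=1$ for some $t$, and $x_m=x(t)$ satisfies (c).

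By (a) the sequence $(y_m)$ is basic. The operators $A,A'$ are now defined on $\bigcup_nH_n$, where \eqref{eq:form} holds. In particular $A$ is injective, so $AH_n=V_n$. Given $h$ and $n$, let $h_0\in H_n$ be such that $Ah_0=Ah-Q_nAh$. By (b), $A'h_0$ vanishes at $Q_nAh$. Thus
\[
\ip{Q_nAh}{A'h}=\ip{A(h-h_0)}{A'(h-h_0)}=|h-h_0|^2\ge\dist(h,H_n)^2 .
\]
For $h=u_i-u_j$ we have $\|A'h\|\le2$, and we get
\[
\|Q_n(x_i-x_j)\|\ge\tfrac12\dist(u_i-u_j,H_n)^2 .
\]
Finally (c) gives $\ip{x_i}{Jx_j}\ge2\ip{u_i}{u_j}-1$, whence $\|x_i+x_j\|\ge2-|u_i-u_j|^2$. By uniform convexity $u_j\mapsto x_j$ is uniformly continuous. Its extension to $S_H$ is the required map.
\end{proof}

\begin{coro}\label{cor:tails}
The space $X$ separates tails in each of the following cases:
\begin{enumerate}
\item $X$ has an infinite dimensional superreflexive subspace;
\item $X$ contains an unconditional basic sequence and $B_X$ embeds into $H$.
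\end{enumerate}
\end{coro}

\begin{proof}
Let $u,u',n$ be as in Definition \ref{def:tails}.

(1) Renorm the subspace and apply Proposition \ref{prop:monotone}, noting that $\dist(u-u',H_n)\ge\ip{u'-u}{u'}\ge1/2$.

(2) By Theorem \ref{thm:known}(2) and \cite[1.d.8 and 1.f]{LT}, the span $Y$ of the sequence can be renormed so that the basis is $1$-unconditional and, for some $q<\infty$, $\|x+y\|^q\ge\|x\|^q+\|y\|^q$ for disjointly supported $x,y$. Let $e$ be given by Theorem \ref{thm:known}(3), so that $Q_ne(u')=e(u')$. Put $s=\|Q_ne(u)-e(u')\|$. If $s\le1$, then
\[
\|e(u)-Q_ne(u)\|^q\le1-(1-s)^q\le qs,
\]
so $\|e(u)-e(u')\|\le s+(qs)^{1/q}$. Since $|u-u'|\ge1$ and $e$ is an embedding, $s$ is bounded below.
\end{proof}

\subsection{Approximation by embeddings}

To make a map on $S_H$ injective, we first replace each point by a finitely supported one. We then add to its image a small vector which records the point and lies far out in the basis. The first lemma allows us to choose ``far out'' in a uniformly continuous way.

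\begin{lemma}\label{lem:location}
Let $0<\delta<1$. There are maps $\tau:S_H\to B_H$ and $a:S_H\to S_H$, and a function $n:S_H\to\N$, such that for every $h\in S_H$,
\[
|\tau(h)-h|^2\le2\delta,\qquad \tau(h)\in H_{n(h)},\qquad a_i(h)=0\ \text{ for } i<n(h).
\]
\end{lemma}

\begin{proof}
Put $s_i=\sum_{j\ge i}h_j^2$, and let $n(h)$ be the largest $i$ with $s_i>\delta$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Put $\tau(h)=(\chi(s_i)h_i)_i$. Each $s_i$ is $2$-Lipschitz in $h$, so $\tau$ is Lipschitz, and it has the two stated properties.

Let $b_i=\min(s_i,\delta)-\min(s_{i+1},\delta)$ and $a_i(h)=\sqrt{b_i/\delta}$. Then $a(h)\in S_H$ and $a_i(h)=0$ for $i<n(h)$. Regard $b=(b_i)$ as a function of $c=(h_j^2)$, defined on the whole positive cone of $\ell_1$, and increase one coordinate $c_j$ by $t$. Then $b_i$ is unchanged for $i>j$, and $b_j$ increases by at most $t$. For $i<j$, $b_i$ does not increase, by concavity of $\min(\cdot,\delta)$. The sum $\sum_ib_i=\min(s_1,\delta)$ does not decrease. Hence $b$ moves by at most $2t$ in $\ell_1$. Changing the coordinates one at a time and using Fatou's lemma, we get $\|b(c)-b(c')\|_1\le2\|c-c'\|_1$. Consequently $|a(h)-a(h')|^2\le4|h-h'|/\delta$.
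\end{proof}

\begin{lemma}\label{lem:compact}
Let $Y\subset X$ have a basis, and let $\kappa=\sup_m\|Q_m\|$. Let $L\subset X$ be compact and $\gamma>0$. For all large $m$,
\[
\|Q_my\|\le2\kappa\dist(y,L)+\gamma\qquad(y\in Y).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\gamma/(4\kappa)$. Take a finite $\sigma$-net $(l_i)$ of $L$, and $z_i\in Y$ with $\|l_i-z_i\|\le\dist(l_i,Y)+\sigma$. For $y\in Y$ we have $\|y-z_i\|\le2\|y-l_i\|+\sigma$, which is at most $2\dist(y,L)+3\sigma$ for a suitable $i$. It remains to take $m$ so large that $\|Q_mz_i\|\le\kappa\sigma$ for all $i$.
\end{proof}

\begin{thm}\label{thm:approx}
Assume that $X$ separates tails and that $B_X$ is an AUR. If a metric space $Z$ embeds into $H$, then every map $f:Z\to S_X$ is a limit of embeddings.
\end{thm}

\begin{proof}
We may assume that $Z\subset S_H$. By Baire's theorem it is enough to approximate $f$ by $\eta$-injective maps, for a fixed $\eta>0$. Extend $f$ to a map $f:B_H\to B_X$. Let $Y,e,\rho$ be as in Definition \ref{def:tails}, let $\kappa=\sup_m\|Q_m\|$, and let $0<\varepsilon\le\min(1/8,\rho/(16\kappa))$. Apply Lemma \ref{lem:location} with $\delta$ so small that $\|f(\tau h)-f(h)\|\le\varepsilon$ on $S_H$.

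The sets
\[
L_n=\{\varepsilon^{-1}(\lambda f(k)-f(k')):\ k,k'\in B_{H_n},\ 0\le\lambda\le2\}
\]
are compact. Lemma \ref{lem:compact} gives $m_1<m_2<\cdots$ such that
\begin{equation}\label{eq:compact}
\|Q_{m_n}y\|\le2\kappa\dist(y,L_n)+\rho/4\qquad(y\in Y).
\end{equation}
Choose linear isometries $U_i:H\to H$ with mutually orthogonal ranges and $U_iH\perp H_{m_i}$. Put
\[
u(h)=\sum_ia_i(h)\,U_i\iota_\eta(h).
\]
Then $\ip{u(h)}{u(h')}=\ip{a(h)}{a(h')}\ip{\iota_\eta(h)}{\iota_\eta(h')}$. So $u$ is a map into $S_H$, and $\ip{u(h)}{u(h')}\le1/2$ when $|h-h'|\ge\eta$. Moreover $u(h)\perp H_{m_{n(h)}}$. Define on $Z$
\[
g(h)=f(\tau h)+\varepsilon\,e(u(h)),\qquad \hat g(h)=g(h)/\|g(h)\| .
\]
Since $d_\infty(g,f)\le2\varepsilon\le1/4$, $\hat g$ is a map into $S_X$ and $d_\infty(\hat g,f)\le4\varepsilon$.

Let $h,h'\in Z$ with $|h-h'|\ge\eta$, and say $n(h)\le n(h')=n$. The number $\lambda=\|g(h')\|/\|g(h)\|$ satisfies $|\lambda-1|\le8\varepsilon\le1$. Both $\tau h$ and $\tau h'$ lie in $B_{H_n}$, so
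\[
g(h')-\lambda g(h)=\varepsilon(y-l),\qquad\text{where } y=e(u(h'))-\lambda e(u(h))\ \text{ and }\ l\in L_n .
\]
By Definition \ref{def:tails}, $\|Q_{m_n}y\|\ge\rho-8\kappa\varepsilon\ge\rho/2$. Then \eqref{eq:compact} gives $\|y-l\|\ge\rho/(8\kappa)$, and therefore
\[
\|\hat g(h')-\hat g(h)\|=\frac{\varepsilon\|y-l\|}{\|g(h')\|}\ge\frac{\varepsilon\rho}{16\kappa}. \qedhere
\]
\end{proof}

The following is a uniform analogue of the notion of $Z$-set.

\begin{defi}
A set $A\subset S_X$ is \emph{negligible} if the identity of $S_X$ is a limit of maps $S_X\to S_X$ whose ranges are apart from $A$.
\end{defi}

\begin{coro}\label{cor:negligible}
In Theorem \ref{thm:approx}, assume also that $S_X$ embeds into $H$. Then $f$ is a limit of embeddings with negligible range.
\end{coro}

\begin{proof}
Let $\mathcal O_j$ be the set of maps $u:Z\to S_X$ for which some map $w:S_X\to S_X$ with $d_\infty(w,\mathrm{id})<1/j$ has range apart from $u(Z)$. It is open. The disjoint union of $Z\subset S_H$ and $S_X$, with the two pieces apart, embeds into $H$. Applying Theorem \ref{thm:approx} to $u\sqcup\mathrm{id}$ shows that $\mathcal O_j$ is dense. The embeddings also form a dense $G_\delta$ set, and we conclude by Baire's theorem.
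\end{proof}

\section{Unknotting in products of balls}\label{sec:unknot}

\subsection{Admissible pairs and shears}

For a Banach space of the form $E=E_0\oplus_\infty\R$ we let
\[
K=(B_E)^{\N},\qquad d(k,k')=\max_i2^{-i}\|k_i-k_i'\| .
\]
A function into $K$ is a map exactly when its coordinates are. Reindexing gives $K\simeq K\times K\simeq K^\N$. We denote by $t_i(k)\in[-1,1]$ the real component of $k_i$, and put
\[
\|k\|_n=\max_{i\le n}\|k_i\|,\qquad\partial_nK=\{k\in K:\|k\|_n=1\}.
\]
Note that $d(k,k')\le\max(\|k-k'\|_n,2^{-n})$.

\begin{defi}
The pair $(X,E)$ is \emph{admissible} if $X$ separates tails, $B_X$ and $B_E$ are AURs, $B_E$ embeds into $H$, and $S_X$ embeds into $K$.
\end{defi}

Until Proposition \ref{prop:ball} we fix an admissible pair. We write
\[
P=S_X\times K,\qquad W_n=S_X\times\partial_nK,
\]
and $p:P\to S_X$ for the projection. Then $\frac12K$ is an AUR, and $P$ embeds both into $\frac12K$ and into $H$. So Corollary \ref{cor:negligible} applies to every subset of $P$.

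\begin{lemma}\label{lem:shear}
For $a\in\frac12K$ and $v\in\frac12B_X$, the formulas
\[
\theta_a(k)=\big(k_i+(1-\|k_i\|)a_i\big)_i,\qquad T_v(x)=\frac{x+v}{\|x+v\|}
\]
define bijections of $K$ and of $S_X$, with $\theta_a(0)=a$. The functions $(a,k)\mapsto\theta_a^{\pm1}(k)$ and $(v,x)\mapsto T_v^{\pm1}(x)$ are uniformly continuous.
\end{lemma}

\begin{proof}
On $E$, the function $y\mapsto y+(1-\|y\|)_+a_i$ is a $\frac12$-Lipschitz perturbation of the identity. Hence it is a bijection with $2$-Lipschitz inverse. It fixes all points outside $B_E$, so it preserves $B_E$. It is $1$-Lipschitz in $a_i$, so its inverse is $2$-Lipschitz in $a_i$.

Clearly $T_v(x)$ is Lipschitz in $(v,x)$. Its inverse is $y\mapsto y/\mu_v(y)-v$, where $\mu_v$ is the gauge of $B_X+v$. Since $\frac12B_X\subset B_X+v\subset\frac32B_X$, this gauge is $2$-Lipschitz and takes values in $[2/3,2]$ on $S_X$. It is Lipschitz in $v$ there, because $B_X+v'\subset(1+2\|v-v'\|)(B_X+v)$.
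\end{proof}

\subsection{Flattening the border}

The next lemma adapts Anderson's treatment of the faces of the Hilbert cube \cite{An}.

\begin{lemma}\label{lem:flat}
For every $n$ there is a homeomorphism $\sigma:K\to K\times K$ which sends $C=\partial_nK\cup\{0\}$ into $\frac12K\times\{0\}$.
\end{lemma}

\begin{proof}
The homeomorphisms of $K$ form a complete space for the metric $d_\infty(g,g')+d_\infty(g^{-1},g'^{-1})$. Let $\mathcal G_0$ be the group of those which fix $0$ and have the form $g_0\times\mathrm{id}$, with $g_0$ acting on finitely many factors. Let $\mathcal G$ be its closure.

Let $j<m$ and $0<\delta<1$, and fix a sign. Take a homeomorphism $(r,t)\mapsto(r',t')$ of the rectangle $[0,1]\times[-1,1]$ which is the identity for $r\le1-\delta$ and sends the side $r=1$ into the side $t=\pm1$. Given $k\in K$, put $(r,t)=(\|k\|_j,t_m(k))$. If $r>1-\delta$, multiply $k_1,\dots,k_j$ by $r'/r$ and replace $t_m(k)$ by $t'$; otherwise do nothing. This defines an element of $\mathcal G_0$, which we call a twist. It sends $\partial_jK$ into $\{t_m=\pm1\}$ and moves points by at most $\max(\delta,2^{1-m})$.

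For each $j$, the set of $g\in\mathcal G$ such that $g(\partial_nK)$ is apart from $\partial_jK$ is open. To see that it is dense, let $g\in\mathcal G_0$. Take $m$ beyond $n$, $j$ and the factors on which $g$ acts. Take twists $\alpha,\beta$ with $\alpha(\partial_nK)\subset\{t_m=1\}$ and $\beta(\partial_jK)\subset\{t_m=-1\}$. Then $g\alpha(\partial_nK)$ is apart from $\beta(\partial_jK)$, so $\beta^{-1}g\alpha$ belongs to our set. It tends to $g$ as $m\to\infty$ and $\delta\to0$.

By Baire's theorem there is $g\in\mathcal G$ such that $\sup\{\|k_j\|:k\in g(C)\}<1$ for every $j$. A radial homeomorphism in each factor makes each of these suprema as small as we wish. After reindexing we obtain a homeomorphism of $K$ onto $K\times K^\N$ which sends $C$ into
\[
\tfrac12K\times\prod_{j\ge1}2^{-j-2}K .
\]
Follow it by the homeomorphism $(k,(l^j)_j)\mapsto(k,(\theta_{k/2}(l^j))_j)$. Every point $(k,l)$ of the new image of $C$ satisfies $k\in\frac12K$ and $l^j-k/2\in2^{-j-1}K$ for all $j$. Hence $l^j\in\frac12K$, and $k=\lim_j2l^j$ uniformly. So on this image $k=c(l)$ for a map $c$, which we extend to a map $c:K^\N\to\frac12K$. The homeomorphism $(k,l)\mapsto(l,\theta_{c(l)}^{-1}(k))$ sends the image into $(\frac12K)^\N\times\{0\}$, and a last reindexing gives $\sigma$.
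\end{proof}

\subsection{Extension of embeddings}

We can now use Klee's trick \cite{Kl}, keeping track of the coordinate in $S_X$.

\begin{prop}\label{prop:unknot}
Let $C=\partial_nK\cup\{0\}$ and $Z\subset S_X\times C$. Let $f:Z\to S_X\times C$ be an embedding with $d_\infty(pf,p|_Z)\le\varepsilon\le1/2$. Then $f$ extends to a homeomorphism $g$ of $P$ with $d_\infty(pg,p)\le2\varepsilon$.
\end{prop}

\begin{proof}
Conjugate by $\mathrm{id}\times\sigma$, with $\sigma$ from Lemma \ref{lem:flat}. We are then given an embedding $f$ between subsets $Z$ and $f(Z)$ of $S_X\times\frac12K$. We need a homeomorphism of $P\times K$ which sends $(z,0)$ to $(f(z),0)$ for $z\in Z$, and moves the coordinate in $S_X$ by at most $2\varepsilon$.

Fix an embedding $j:P\to\frac12K$. For $z=(x,k)\in Z$ with $f(z)=(x',k')$, put
\[
v(jz)=x'-x,\qquad a(jz)=k,\qquad b(jz)=k',\qquad c(fz)=jz .
\]
These are maps, since $j$ and $f$ are embeddings. Extend them to maps $v:K\to\varepsilon B_X$, $a,b:K\to\frac12K$ and $c:P\to\frac12K$. By Lemma \ref{lem:shear}, the following are homeomorphisms of $P\times K$:
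\begin{align*}
g_1(z,l)&=(z,\theta_{j(z)}l),\\
g_2(x,k,l)&=(T_{v(l)}x,\ \theta_{b(l)}\theta_{a(l)}^{-1}k,\ l),\\
g_3(z,l)&=(z,\theta_{c(z)}^{-1}l).
\end{align*}
For $z\in Z$ they act successively by $(z,0)\mapsto(z,jz)\mapsto(fz,jz)\mapsto(fz,0)$. Only $g_2$ moves the coordinate in $S_X$, and $\|T_vx-x\|\le2\|v\|$.
\end{proof}

\section{Shrinking the fibres}\label{sec:shrink}

We use the sets $\mathcal N_Z$ of Lemma \ref{lem:bing} for the projection $p:P\to S_X$. If $\beta$ is an increasing homeomorphism of $[0,1]$, we denote by $\Lambda_{n,\beta}$ the homeomorphism of $P$ which multiplies $k_1,\dots,k_n$ by $\beta(\|k\|_n)/\|k\|_n$ and keeps the other coordinates. Points with $\|k\|_n=0$ are fixed, and $p\Lambda_{n,\beta}=p$.

\subsection{Fibres which meet the border}

\begin{lemma}\label{lem:zero}
Let $A\subset S_X$ be negligible and $Z=A\times\{0\}$. Then $p$ is a limit of elements of $\mathcal N_Z$ which are uniformly injective at $Z$.
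\end{lemma}

\begin{proof}
We check the hypothesis of Lemma \ref{lem:bing}. Let $0<\eta<1$ and $0<\varepsilon<\eta/3$, and take $m$ with $2^{-m}<\eta$. Let $w:S_X\to S_X$ be a map with $d_\infty(w,\mathrm{id})<\varepsilon$ and range apart from $A$. Approximating $wp$ by Theorem \ref{thm:approx}, we find an embedding $u:W_m\to S_X$ within $\varepsilon$ of $p$, with range apart from $A$.

The function equal to the identity on $Z$ and to $z\mapsto(u(z),0)$ on $W_m$ is an embedding, because the two pieces are apart and so are their images. By Proposition \ref{prop:unknot} it extends to a homeomorphism $g$ of $P$ with $d_\infty(pg,p)\le2\varepsilon$. By uniform continuity there are $0<\gamma<\varepsilon$ and $0<r<1$ such that
\[
\|k\|_m\ge r\quad\Longrightarrow\quad\dist(pg(x,k),A)\ge\gamma .
\]
Choose $\beta$ with $\beta(\eta)=r$ and let $q=pg\Lambda_{m,\beta}$. Since $g\Lambda_{m,\beta}$ fixes $Z$ pointwise, $q\in\mathcal N_Z$ and $q(a,0)=a$ for $a\in A$. Also $d_\infty(q,p)\le2\varepsilon$. If $a\in A$ and $\|q(x,k)-a\|<\gamma$, then $\|k\|_m<\eta$ and $\|x-a\|<3\varepsilon<\eta$. So $q$ is $\eta$-injective at $Z$.
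\end{proof}

\begin{coro}\label{cor:border}
For every $n$, $p$ is a limit of elements of $\mathcal N_P$ which are uniformly injective at $W_n$.
\end{coro}

\begin{proof}
Let $0<\varepsilon\le1/2$. Corollary \ref{cor:negligible} gives an embedding $u:W_n\to S_X$ within $\varepsilon$ of $p$, with negligible range $A$. Extend $z\mapsto(u(z),0)$ to a homeomorphism $g$ by Proposition \ref{prop:unknot}. Let $q$ be given by Lemma \ref{lem:zero}, within $\varepsilon$ of $p$. Then $qg\in\mathcal N_P$ is uniformly injective at $W_n$ and within $3\varepsilon$ of $p$.
\end{proof}

\subsection{The projection as a limit of homeomorphisms}

Fibres close to the border are now small. The others will be pushed towards the centre, slowly enough for the first ones to stay small.

\begin{prop}\label{prop:absorb}
If $(X,E)$ is admissible, then $S_X\times K\simeq S_X$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:bing} with $Z=P$. Let $0<\eta<1$ and $0<\varepsilon<\eta/3$. Take integers $n,N$ with $2^{-n}<\eta$ and $N>4/\eta$. By Corollary \ref{cor:border} there is $q\in\mathcal N_P$, uniformly injective at $W_n$, with $d_\infty(q,p)<\varepsilon$.

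Write $z=(x,k)$ and $z'=(x',k')$. The point $z$ is within $1-\|k\|_n$ of $W_n$, and $q$ is uniformly continuous. So for every $s>0$, all small enough $s'>0$ satisfy
\begin{equation}\label{eq:levels}
\|k\|_n\ge1-s',\quad\|qz-qz'\|<s'\quad\Longrightarrow\quad\|k-k'\|_n<s .
\end{equation}
Put $s_1=1/N$. For $1\le j<N$ choose $0<s_{j+1}\le s_j/2$ so that \eqref{eq:levels} holds with $s=s_j/2$ and $s'=s_{j+1}$. Put $s_{N+1}=0$. Choose $\beta$ with
\[
\beta(1-s_j)=\frac j{N+1}\qquad(1\le j\le N+1),
\]
and let $\Lambda=\Lambda_{n,\beta}$. Write $\Lambda z=(x,\tilde k)$ and $\Lambda z'=(x',\tilde k')$.

Assume $\|qz-qz'\|<\min(s_N,\varepsilon)$. Then $\|x-x'\|<3\varepsilon<\eta$. We claim that $\|\tilde k-\tilde k'\|_n\le4/N$. Say $r=\|k\|_n\ge r'=\|k'\|_n$. If $r<1-s_2$, then $\beta(r),\beta(r')\le2/N$ and the claim holds. Otherwise $1-s_{j+1}\le r\le1-s_{j+2}$ for some $1\le j<N$. By \eqref{eq:levels}, $\|k-k'\|_n<s_j/2$, so $r'\ge1-s_j$. Since $r\ge1/2$,
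\[
\|\tilde k-\tilde k'\|_n\le\beta(r)-\beta(r')+\Big\|\frac kr-\frac{k'}{r'}\Big\|_n\le\frac2{N+1}+\frac{s_j}r\le\frac4N .
\]
This proves the claim, and hence $d(\Lambda z,\Lambda z')<\eta$. Thus $q\Lambda^{-1}\in\mathcal N_P$ is $\eta$-injective and within $\varepsilon$ of $p$.
\end{proof}

\begin{prop}\label{prop:ball}
If $(X,E)$ is admissible, then $B_X\simeq S_X$.
\end{prop}

\begin{proof}
Let $R=S_X\times[0,1]$. Shifting the real coordinates gives $[0,1]\times K\simeq K$. With Proposition \ref{prop:absorb}, this yields a homeomorphism $R\to P$ which sends the two ends $S_X\times\{0\}$ and $S_X\times\{1\}$ onto the subsets
\[
F_-=S_X\times\{t_1=-1\},\qquad F_+=S_X\times\{t_1=1\}
\]
of $W_1$. In particular $R\simeq S_X$, and we have to prove $R\simeq B_X$.

\medskip
\emph{Claim. For every $\eta>0$ there is a homeomorphism $G$ of $R$ which fixes $S_X\times\{1\}$ pointwise and satisfies $\diam G(S_X\times\{0\})<\eta$.}
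\medskip

It is enough to prove the corresponding statement for $P$, $F_+$ and $F_-$. By Corollary \ref{cor:negligible} and Proposition \ref{prop:unknot}, some homeomorphism $g$ of $P$ fixes $F_+$ pointwise and sends $F_-$ onto $A\times\{0\}$, with $A$ negligible. In particular there is $x_0\in S_X$ with $\gamma=\dist(-x_0,A)>0$. Let $x_0^*$ be a norming functional of $x_0$, and put
\[
\pi_0x=x-x_0^*(x)x_0,\qquad L_sx=x+s\|\pi_0x\|x_0,\qquad N_sx=L_sx/\|L_sx\| .
\]
Each $L_s$ is positively homogeneous, with inverse $L_{-s}$. So $N_s$ is a bijection of $S_X$ with inverse $N_{-s}$, and $N_sx$ is Lipschitz in $(s,x)$ for bounded $s$.

If $x\in A$ and $x_0^*(x)<0$, then
\[
\gamma\le\|x+x_0\|\le\|\pi_0x\|+1-|x_0^*(x)|\le2\|\pi_0x\| .
\]
Hence $x_0^*(x)\ge-(2/\gamma)\|\pi_0x\|$ for all $x\in A$. For $s>2/\gamma$ we get $L_sx=\pi_0x+cx_0$ with $c>0$ and $c\ge(s-2/\gamma)\|\pi_0x\|$. Therefore $N_s\to x_0$ uniformly on $A$ as $s\to\infty$. The claim follows by composing $g$ with $(x,k)\mapsto(N_{s(1-\|k_1\|)}x,k)$ for large $s$.

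Now consider $\pi:R\to B_X$, $\pi(x,t)=tx$. Given $\eta$ and $0<\varepsilon<1$, rescale $G$ so that it acts on $S_X\times[0,\varepsilon]$, and extend it by the identity. Then $d_\infty(\pi G^{-1},\pi)\le2\varepsilon$. Suppose $\|\pi z_i-\pi z_i'\|\to0$. Along a subsequence, the second coordinates of $z_i$ and $z_i'$ tend to a common limit $t$. If $t>0$, then $d(z_i,z_i')\to0$. If $t=0$, then $\limsup d(Gz_i,Gz_i')\le\diam G(S_X\times\{0\})$. In both cases $d(Gz_i,Gz_i')<\eta$ for some $i$. So $\pi G^{-1}$ is $\eta$-injective, and Lemma \ref{lem:bing} gives $R\simeq B_X$.
\end{proof}

\subsection{From embeddings to homeomorphisms}

\begin{thm}\label{thm:main}
Let $X$ contain an infinite dimensional superreflexive subspace or an unconditional basic sequence. The following are equivalent:
\begin{enumerate}
\item $S_X\simeq S_H$;
\item $B_X\simeq B_H$;
\item $B_X$ embeds into $H$ and is an AUR.
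\end{enumerate}
\end{thm}

\begin{proof}
Radial extension gives (1) $\Rightarrow$ (2), and Theorem \ref{thm:known}(1) gives (2) $\Rightarrow$ (3). Assume (3) and let $E=X\oplus_\infty H\oplus_\infty\R$. By Corollary \ref{cor:tails}, both $(X,E)$ and $(H,E)$ are admissible. Since $K=(B_X\times B_H\times[-1,1])^\N$, Propositions \ref{prop:absorb} and \ref{prop:ball} give
\[
S_X\simeq S_X\times K\simeq B_X\times K\simeq K\simeq B_H\times K\simeq S_H\times K\simeq S_H. \qedhere
\]
\end{proof}

Every infinite dimensional subspace of $L_1[0,1]$ contains some $\ell_p$ \cite{Al}, and its ball embeds into $H$ by the Mazur map. So in the setting of Kalton's example, $S_X\simeq S_H$ holds exactly when $B_X$ is an AUR.

\section{Uniformly convex spaces}\label{sec:uc}

\subsection{Generalized expanders}

The next definition is a version for balls of the Poincar\'e obstructions to coarse embeddability found by Tessera \cite{Te} and Ostrovskii \cite{Os}. The separation argument in Proposition \ref{prop:exp} is theirs.

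\begin{defi}\label{def:exp}
The ball $B_X$ \emph{contains generalized expanders} if there is $C$ such that for every $\alpha>0$ one can find a finite set $F\subset B_X$ and probability measures $\mu,\nu$ on $F\times F$ as follows: $\mu$ is carried by pairs with $\|x-y\|\le\alpha$, $\nu$ is carried by pairs with $\|x-y\|\ge1/2$, and for every $f:F\to\R$,
\begin{equation}\label{eq:poincare}
\int|f(x)-f(y)|^2\,d\nu\le C\int|f(x)-f(y)|^2\,d\mu .
\end{equation}
\end{defi}

Only the distance $1/2$ is tested. That one scale is enough will follow from a variant of the Chebyshev centre construction.

\begin{lemma}\label{lem:smooth}
Let $D$ be a closed ball in a uniformly convex space and $M$ a metric space. Let $f:\Omega\to D$ and $\psi:\Omega\to M$ be functions on a nonempty set, and let $\delta,c>0$ be such that $d(\psi\omega,\psi\omega')\le\delta$ implies $\|f\omega-f\omega'\|\le c$. Then there is a map $r:M\to D$ with $\|r\psi\omega-f\omega\|\le c$ for all $\omega$.
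\end{lemma}

\begin{proof}
Let $L=(\diam D)^2/\delta$. For $m\in M$ and $y\in D$ put
\[
\Phi_m(y)=\sup_\omega\big(\|y-f\omega\|^2-L\,d(m,\psi\omega)\big).
\]
The square of the norm is uniformly convex on bounded sets. So for $s>0$ there is $\gamma>0$, independent of $m$, such that
\[
\Phi_m\Big(\frac{y+y'}2\Big)\le\frac{\Phi_m(y)+\Phi_m(y')}2-\gamma\qquad\text{if }\|y-y'\|\ge s .
\]
Hence the continuous convex function $\Phi_m$ has a unique minimizer $r(m)$ on $D$, and $\Phi_m(y)\ge\min\Phi_m+2\gamma$ when $\|y-r(m)\|\ge s$. Since $|\Phi_m-\Phi_{m'}|\le Ld(m,m')$, we get $\|r(m)-r(m')\|<s$ when $Ld(m,m')<\gamma$. Finally, for $m=\psi\omega$,
\[
\|r(m)-f\omega\|^2\le\Phi_m(r(m))\le\Phi_m(f\omega)\le c^2. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:exp}
Let $X$ be separable and uniformly convex. Then $B_X$ embeds into $H$ if and only if it does not contain generalized expanders.
\end{prop}

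\begin{proof}
Summing over coordinates, \eqref{eq:poincare} holds for functions into $H$. For an embedding, its left side stays bounded below while its right side tends to $0$ with $\alpha$. This proves one direction.

Conversely, take $0<\alpha<1/2$ for which no $F,\mu,\nu$ exist with $C=9$. Call a pair \emph{near} if $\|x-y\|\le\alpha$ and \emph{far} if $\|x-y\|\ge1/2$. Let $F\subset B_X$ be finite. In $\R^{F\times F}$, consider the convex cone of kernels $|f(x)-f(y)|^2$ with $f:F\to H$, and the open convex set of kernels which are $<1$ on near pairs and $>9$ on far pairs.

Suppose they are disjoint. Then some nonzero functional is $\le0$ on the first and $\ge0$ on the second. It must have the form $\nu-\mu$, with nonnegative measures $\mu$ on near pairs and $\nu$ on far pairs, and $\|\mu\|\le9\|\nu\|$. So $\nu\neq0$, and testing on an injective $f$ shows that $\mu\ne0$. Normalizing $\mu$ and $\nu$ contradicts the choice of $\alpha$.

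Thus each finite $F\ni0$ has a function $f_F:F\to H$ with $f_F(0)=0$, which sends near pairs to distance at most $1$ and far pairs to distance at least $3$. For fixed $x$ we have $|f_F(x)|\le\lceil1/\alpha\rceil$ once $F$ contains a suitable subdivision of $[0,x]$. An ultraproduct over $F$ gives a bounded function $f$ from $B_X$ into a Hilbert space with the same two properties.

Lemma \ref{lem:smooth}, with $\psi=\mathrm{id}$, gives a bounded map $\phi$ with $|\phi-f|\le1$. Its range is separable, so we may take it in $H$. It sends far pairs to distance at least $1$. A second use of the lemma, with $\psi=\phi$, gives a map $r:H\to B_X$ with $\|x-r\phi x\|\le1/2$ on $B_X$. Then $\Theta x=2(x-r\phi x)$ is a map of $B_X$ into itself, and
\[
x=\sum_{j\ge0}2^{-j}\,r(\phi\Theta^jx)\qquad(x\in B_X).
\]
This formula shows that the map $x\mapsto(2^{-j}\phi\Theta^jx)_{j\ge0}\in\ell_2(H)$ has a uniformly continuous inverse.
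\end{proof}

Combining Theorem \ref{thm:known}(1), Theorem \ref{thm:main} and Proposition \ref{prop:exp}, we reach our characterization.

\begin{coro}\label{cor:main}
For a separable infinite dimensional uniformly convex space $X$, the following are equivalent:
\begin{enumerate}
\item $S_X$ is uniformly homeomorphic to $S_{\ell_2}$;
\item $S_X$ embeds uniformly into a Hilbert space;
\item $B_X$ does not contain generalized expanders.
\end{enumerate}
\end{coro}

\begin{coro}\label{cor:local}
Let $X$ be uniformly convex with $S_X\simeq S_H$, and let $Z$ be finitely representable in $\ell_2(X)$. Then $S_Y\simeq S_H$ for every separable infinite dimensional quotient $Y$ of $Z$.
\end{coro}

\begin{proof}
It is enough to embed $S_Y$ into a Hilbert space. Extend an embedding $\phi:S_X\to S_H$ to $X$ by positive homogeneity. For each $\varepsilon>0$ there is $C$ with
\[
|\phi x-\phi y|\le C\|x-y\|+\varepsilon(\|x\|+\|y\|),
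\]
and likewise with $|\phi x-\phi y|$ and $\|x-y\|$ exchanged. Summing squares, we see that $\phi$ acts coordinatewise as an embedding of $S_{\ell_2(X)}$ (compare \cite{Mi}). Embeddings pass to ultrapowers with the same moduli, so $S_Z$ embeds into a Hilbert space. Finally, if $z,z'\in S_Z$ are the norm one liftings of $y,y'\in S_Y$, then $\|z-z'\|\ge\|y-y'\|$ and $\|z+z'\|\ge2-\|y-y'\|$. Since $\ell_2(X)$ is uniformly convex, so is $Z$, and the lifting is an embedding.
\end{proof}

The moduli of the embedding of $S_Y$ built in this proof, and of its inverse, depend only on $X$ and $\phi$.

\subsection{Uniformly curved spaces}

Following Pisier \cite{Pi}, let $\Delta_X(\varepsilon)$ be the supremum of the norms of $T\otimes\mathrm{id}_X:L_2(m;X)\to L_2(m';X)$, over all measures $m,m'$ and all operators $T$ of norm at most $1$ on $L_1$ and on $L_\infty$, and at most $\varepsilon$ on $L_2$. The space $X$ is \emph{uniformly curved} if $\Delta_X(\varepsilon)\to0$ as $\varepsilon\to0$. This is an isomorphic invariant which implies superreflexivity, and it holds for all subspaces of quotients of $\theta$-Hilbertian spaces \cite{Pi}.

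\begin{coro}\label{cor:curved}
If $X$ is separable, infinite dimensional and uniformly curved, then $S_X\simeq S_H$.
\end{coro}

\begin{proof}
We adapt the argument used for expanders in \cite{Pi}. We may assume $X$ uniformly convex. Suppose $B_X$ contains generalized expanders, and let $C,\alpha,F,\mu,\nu$ be as in Definition \ref{def:exp}. Let $m$ be the mean of the four marginals of $\mu$ and $\nu$, and discard the points of $F$ of mass zero. Put
\[
Df(x,y)=f(x)-f(y),\qquad \mathcal Lf(x)=\frac1{m(x)}\sum_y(\mu(x,y)+\mu(y,x))\,Df(x,y).
\]
Then $e^{-t\mathcal L}$ is a symmetric Markov semigroup on $L_2(m)$, and $\ip{\mathcal Lf}{f}=\int|Df|^2d\mu$. The operator $D:L_s(m)\to L_s(\nu)$ has norm at most $4$ for $s=1,\infty$. By \eqref{eq:poincare} and the spectral theorem, $De^{-t\mathcal L}:L_2(m)\to L_2(\nu)$ has norm at most $\sqrt{C/t}$.

The inclusion $\xi:F\to B_X$ satisfies $\|\mathcal L\xi\|_\infty\le4\alpha$, so $\|\xi-e^{-t\mathcal L}\xi\|_\infty\le4\alpha t$. Therefore
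\[
\tfrac12\le\|D\xi\|_{L_2(\nu;X)}\le8\alpha t+4\Delta_X(\sqrt{C/t}).
\]
This fails if we take first $t$ large and then $\alpha$ small. Corollary \ref{cor:main} concludes.
\end{proof}

Hence the spaces which are sphere equivalent to a uniformly curved space, studied in \cite{Mi}, form a single equivalence class in the separable infinite dimensional case.

\subsection{The extreme of an interpolation scale}

We end with the situation of \cite{CFGT}. A compatible couple of complex spaces is \emph{regular} if $X_0\cap X_1$ is dense in both, and $X_\theta$ denotes the complex interpolation space. Neither a decomposition nor the convergence of Daher's maps is needed below.

\begin{coro}\label{cor:scale}
Let $(X_0,X_1)$ be a regular couple of separable uniformly convex spaces with $S_{X_0}\simeq S_H$. Then $S_{X_1}\simeq S_H$ if and only if there are $\theta_n\uparrow1$ and embeddings $S_{X_{\theta_n}}\to S_H$ which, together with their inverses, have a common modulus of continuity.
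\end{coro}

\begin{proof}
Each $X_\theta$ is isometrically a quotient of a subspace of a space $L_2(X_0)\oplus_2L_2(X_1)$, namely the space of boundary values of analytic functions used in \cite{Da}. This subspace is finitely representable in $\ell_2(X_0\oplus_2X_1)$. If $S_{X_1}\simeq S_H$, the proof of Corollary \ref{cor:local}, with one embedding for each summand, gives embeddings of the $S_{X_\theta}$ with moduli independent of $\theta$.

Conversely, let $x\in X_0\cap X_1$ and $x^*\in(X_0+X_1)^*$. The basic interpolation estimates are
\[
\|x\|_\theta\le\|x\|_0^{1-\theta}\|x\|_1^\theta,\qquad|x^*(x)|\le\|x^*\|_{X_0^*}^{1-\theta}\|x^*\|_{X_1^*}^\theta\|x\|_\theta .
\]
The functionals $x^*$ separate the points of $X_1$, so by reflexivity they are norm dense in $X_1^*$. It follows that $\|x\|_\theta\to\|x\|_1$ as $\theta\to1$. Hence $X_1$ is isometric to a subspace of an ultraproduct of the $X_{\theta_n}$, and its sphere embeds into a Hilbert space. By regularity $X_1$ is infinite dimensional, so Corollary \ref{cor:main} applies.
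\end{proof}

The assumption on $X$ in Theorem \ref{A} was used only to separate tails. By Gowers' dichotomy \cite{Go}, an infinite dimensional space which fails it is saturated with hereditarily indecomposable subspaces that are not superreflexive.

\begin{question}
Does every infinite dimensional space of finite cotype separate tails? If so, Theorem \ref{A} holds for all infinite dimensional Banach spaces.
\end{question}

\end{document}
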